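\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Le}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}

\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\title{The Tits Alternative for $CAT(0)$ Spaces Without 3-Flats}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \emph{Mathematics Subject Classification.} Primary 20F67, 20F65; Secondary 53C23, 60B15.}
\thanks{\emph{Key words and phrases.} Tits alternative, Tits boundary, $CAT(0)$, free subgroup, random walk.}

\begin{abstract}
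We prove the Tits alternative for groups acting properly and cocompactly on a $CAT(0)$ space without 3-flats: every subgroup is virtually abelian or contains an undistorted free group of rank two. We assume no cell structure, no geodesic completeness and no bound on the dimension. We also show that in a finitely generated subgroup that is not virtually abelian, two random elements generate such a free group with probability tending to one. The proof combines a ping-pong criterion, valid in all proper $CAT(0)$ spaces, with a theorem on branch points of the Tits boundary near the endpoints of an axis.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about free subgroups of groups acting on $CAT(0)$ spaces. Our $CAT(0)$ spaces are proper, and an action is called \emph{geometric} if it is isometric, properly discontinuous and cocompact. An \emph{$n$-flat} is an isometrically embedded copy of $\R^n$.

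J. Tits (\cite{T}) proved that a finitely generated linear group is virtually solvable or contains a free group of rank two. It is a long-standing question whether the same alternative holds for all subgroups of a group $\Gamma$ acting geometrically on a $CAT(0)$ space $X$ (Question 2.8 of \cite{Be}). The answer is positive when $X$ is a cube complex (M. Sageev--D. Wise \cite{SW}), the universal cover of a closed real analytic 4-manifold (X. Xie \cite{X1}) or a piecewise Riemannian 2-complex (D. Osajda--P. Przytycki \cite{OP}). Each of these proofs depends on the local structure of $X$. For general $X$, it was shown only recently that torsion subgroups of $\Gamma$ are finite (J. Hou--H. Izeki--R. Ji--A. Karlsson--Y. Wu \cite{HIJKW}).

More is known if one asks only whether $\Gamma$ itself contains a free group, since this follows from rank rigidity. That weaker alternative holds for closed manifolds (W. Ballmann--P. Eberlein \cite{BE}), for 2-complexes (W. Ballmann--M. Brin \cite{BBr}) and for geodesically complete spaces without 3-flats (S. Stadler \cite{St}). These arguments need the cocompactness of $\Gamma$, and a subgroup of $\Gamma$ need not act cocompactly on any convex subset of $X$.

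Our main theorem answers the question, for all subgroups, whenever $X$ has no 3-flats.

\vspace{3mm}

\noindent
{\bf Theorem \ref{main}.}
\emph{Let $\Gamma$ act geometrically on a $CAT(0)$ space without 3-flats. Then every subgroup of $\Gamma$ either is virtually $\Z^k$ with $k\le 2$, or contains a free group of rank two that is undistorted in $\Gamma$.}

\vspace{3mm}

The theorem applies to all $CAT(0)$ groups with a one-dimensional ideal boundary, and to closed nonpositively curved manifolds of any dimension whose universal cover has no 3-flats. For 2-complexes it gives a new proof of the cocompact case of \cite{OP}. (The theorem of \cite{OP} also covers complexes that admit no cocompact action.)

The free subgroups are in fact generic. Call a probability measure $\mu$ on a group \emph{admissible} if it is symmetric and its support is a finite generating set. Results like the next one are known for linear groups (R. Aoun \cite{A}) and for actions on Gromov hyperbolic spaces (S. Taylor--G. Tiozzo \cite{TT}).

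\vspace{3mm}

\noindent
{\bf Theorem \ref{random}.}
\emph{Let $\Gamma$ be as in Theorem \ref{main}, $G\le\Gamma$ a finitely generated subgroup that is not virtually abelian, and $\mu$ an admissible measure on $G$. Then, with probability tending to $1$ as $n\ra\infty$, two independent elements with law $\mu^{*n}$ freely generate a free group that is undistorted in $\Gamma$.}

\vspace{3mm}

Let $g^+$, $g^-$ denote the endpoints of an axis of a hyperbolic isometry $g$, and $d_T$ the Tits metric. K. Ruane (\cite{Ru}) showed that $\langle g_1,g_2\rangle$ contains a free group of rank two if the four distances $d_T(g_1^\pm,g_2^\pm)$ exceed $\pi$. X. Xie (Section 5 of \cite{X2}) allowed these distances to equal $\pi$ when $X$ is a piecewise Euclidean 2-complex whose angles are rational multiples of $\pi$. For elements of $\Gamma$ we obtain a criterion with the optimal constant and no condition on angles.

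\vspace{3mm}

\noindent
{\bf Corollary \ref{two}.}
\emph{Let $\Gamma$ be as in Theorem \ref{main} and $g_1,g_2\in\Gamma$ hyperbolic. Then either some nontrivial powers of $g_1$ and $g_2$ commute, or $\langle g_1,g_2\rangle$ contains a free group of rank two. The second case occurs whenever $d_T(g_1^+,g_2^+)$ and $d_T(g_1^+,g_2^-)$ both exceed $\pi/2$.}

\vspace{3mm}

The difficulty in proving such results lies at Tits distance exactly $\pi$. A reduced word in two suitable elements traces a broken geodesic that is almost straight at each corner, but in the presence of flats the small deviations may add up, and the path may close. We prevent this with an invariant subset of the ideal boundary $\p_\infty X$ that omits one particular value of the deviation.

Suppose a random walk on a group $G$ has positive drift in $X$, and let $M\subset\p_\infty X$ be the support of its hitting measure. A \emph{gap} consists of a closed $G$-invariant set $A\subset\p_\infty X$ and a number $r\in(0,\pi/2)$ such that every point of $M$ is within Tits distance $r$ of $A$, while for some $p,q\in M$ no point of $A$ is both within $r$ of $p$ and within $\pi-r$ of $q$. The following criterion needs no assumption on flats or on discreteness.

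\vspace{3mm}

\noindent
{\bf Theorem \ref{criterion}.}
\emph{Let $G$ act isometrically on a proper $CAT(0)$ space, and let $\mu$ be an admissible measure with positive drift. If there is a gap, then with probability tending to $1$, two independent elements with law $\mu^{*n}$ freely generate a free group with quasi-isometrically embedded orbits.}

\vspace{3mm}

When $G\le\Gamma$ and $X$ has no 3-flats, we show that there is a gap unless $G$ fixes a point at infinity (Theorem \ref{gap}). If there is no gap, then $M$ has Tits diameter $\pi$. In the harder of two cases, $M$ also contains points that branch off a Tits geodesic arbitrarily close to the endpoint of an axis. The next theorem shows that these two properties are incompatible. By a \emph{semicircle} we mean a minimal geodesic $[0,\pi]\ra\p_TX$ in the Tits boundary.

\vspace{3mm}

\noindent
{\bf Theorem \ref{branch}.}
\emph{Let $\Gamma$ act geometrically on a $CAT(0)$ space $X$ without 3-flats, and let $g\in\Gamma$ be hyperbolic. There are $t_0,\epsilon>0$ with the following property. Let $\sigma$, $\sigma'$ be semicircles from $g^+$ to $g^-$, let $0<t\le t_0$, and let $\zeta\in\p_TX$ satisfy $0<d_T(\zeta,\sigma(t))\le\epsilon t$. If the segment from $\sigma(t)$ to $\zeta$ meets $\sigma$ only at $\sigma(t)$, then $d_T(\zeta,g^j\sigma'(\pi-t))>\pi$ for some $j\in\{-1,0,1\}$.}

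\vspace{3mm}

Several ideas come from earlier work. Random walks and the theorem of A. Karlsson and G. Margulis (\cite{KM}) were applied to subgroups of $CAT(0)$ groups in \cite{HIJKW}. Our ping-pong argument rests on the $\pi$-convergence property of P. Papasoglu and E. Swenson (\cite{PS}). Dual points and circumcenters of invariant sets were used to study rank rigidity by W. Ballmann--S. Buyalo (\cite{BBu}), D. Guralnik--E. Swenson (\cite{GS}) and R. Ricks (\cite{Ri}), and our two cases parallel the distinction between nonminimal and minimal boundary actions in \cite{Ri} and \cite{St}. We use no rank rigidity theorem. We do not settle the Tits alternative for spaces that contain 3-flats.

Section 2 collects facts about ideal boundaries, parallel sets and random walks. In Section 3 we prove Theorem \ref{branch}, and in Section 4, which is independent of Section 3, we prove Theorem \ref{criterion}. Section 5 establishes the existence of gaps. In Section 6 we deduce Theorems \ref{random} and \ref{main} and give some applications.

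\section{Preliminaries}

Facts stated in this section without a reference can be found in \cite{B} or \cite{BH}. Throughout, $X$ is a proper $CAT(0)$ space with a base point $x_0$, and $N_r(B)$ denotes the closed $r$-neighborhood of a set $B$.

\subsection{Ideal Boundary and Busemann Functions}

The space $\ol X=X\cup\p_\infty X$ is compact and metrizable in the cone topology. Limits, and open or closed subsets of $\p_\infty X$, always refer to this topology. For $x\in X$ and $\xi\in\p_\infty X$, let $c_{x\xi}$ be the unit speed ray from $x$ to $\xi$, and $x\xi$ its image. We write $\angle_T$ for the Tits angle and $\p_TX$ for $(\p_\infty X,d_T)$.

Let $b_\xi$ be the Busemann function of $\xi$ with $b_\xi(x_0)=0$. It is convex and 1-Lipschitz, and it decreases at unit speed along every ray to $\xi$. The value $b_\xi(x)$ is continuous in $(\xi,x)$, and $b_{g\xi}(gx)-b_{g\xi}(gy)=b_\xi(x)-b_\xi(y)$ for every isometry $g$.

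\begin{Prop}\label{basic}
Let $x\in X$ and $\xi,\eta\in\p_\infty X$.\newline
\emph{(i)} $\p_TX$ is a $CAT(1)$ space in which points at finite distance are joined by a minimal geodesic, and $\angle_T=\min\{d_T,\pi\}=\sup_{y\in X}\angle_y$;\newline
\emph{(ii)} $\angle_x$ is continuous on $(\ol X-\{x\})^2$, so $\angle_T$ is lower semicontinuous;\newline
\emph{(iii)} $d(c_{x\xi}(s),c_{x\eta}(s))/s$ is nondecreasing in $s$, with limit $2\sin(\angle_T(\xi,\eta)/2)\le d_T(\xi,\eta)$;\newline
\emph{(iv)} $\lim_{s\ra\infty}b_\xi(c_{x\eta}(s))/s=-\cos\angle_T(\xi,\eta)$.
\end{Prop}

Part (iv) follows from the law of cosines, since $\angle_T$ is the monotone limit of comparison angles. A convex function on $[0,\infty)$ with nonpositive asymptotic slope is nonincreasing, so we have:

\begin{Cor}\label{monotone}
If $d_T(\xi,\eta)\le\pi/2$, then $b_\xi$ is nonincreasing along every ray to $\eta$.
\end{Cor}

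\subsection{Spaces Without 3-Flats}

The following is a special case of Theorem C of \cite{K}.

\begin{Th}\emph{(B. Kleiner \cite{K})}\label{kleiner}
Suppose $X$ admits a cocompact isometric action and has no 3-flats. Then $\p_TX$ has geometric dimension at most $1$, and every asymptotic cone of $X$ has geometric dimension at most $2$.
\end{Th}

Thus small balls in $\p_TX$ are $\R$-trees, and embedded paths in $\p_TX$ are local geodesics (see Section 2 of \cite{X2}, or \cite{Ri}). In a $CAT(1)$ space, local geodesics of length at most $\pi$ are minimal, and minimal geodesics of length less than $\pi$ are determined by their endpoints. This gives:

\begin{Cor}\label{tree}
Let $X$ be as in Theorem \ref{kleiner}. In $\p_TX$:\newline
\emph{(i)} an embedded path of length at most $\pi$ is a minimal geodesic;\newline
\emph{(ii)} a geodesic triangle with perimeter less than $2\pi$ is a tripod;\newline
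\emph{(iii)} two distinct semicircles with the same endpoints form an isometrically embedded circle of length $2\pi$.
\end{Cor}

\subsection{Centralizers and Parallel Sets}\label{parallel}

Let $\Gamma$ act geometrically on $X$. The finite subgroups of $\Gamma$ have bounded order, and the elements of infinite order are hyperbolic. If $\Gamma$ is infinite, then it has an element of infinite order (Theorem 11 of \cite{Sw}). Every amenable subgroup of $\Gamma$ is virtually $\Z^k$ for some $k$ (Corollary B of \cite{AB}).

We write $C(S)$ for the centralizer in $\Gamma$ of a subset $S$. The next lemma is well known (\cite{Ru}, \cite{Sw}).

\begin{Le}\label{centralizer}
Let $S\subset\Gamma$ be finite and $a\ge0$. Then $C(S)$ acts cocompactly on the closed convex set $X(S,a)=\{x\in X: d(x,sx)\le a\text{ for all }s\in S\}$.
\end{Le}

\begin{proof}
Let $Q\subset X$ be compact with $\Gamma Q=X$, and consider the $\gamma\in\Gamma$ for which $\gamma Q$ meets $X(S,a)$. By properness the tuples $(\gamma^{-1}s\gamma)_{s\in S}$ take only finitely many values, realized say by $\gamma_1,\dots,\gamma_m$. Each such $\gamma$ lies in some coset $C(S)\gamma_i$, so $X(S,a)\subset C(S)\cdot\bigcup_i\gamma_iQ$.
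\end{proof}

Let $g\in\Gamma$ be hyperbolic, with translation length $|g|$. The union $P$ of all lines parallel to an axis of $g$ is closed and convex, and splits as $P=\R\times Y$ with $Y$ a proper $CAT(0)$ space. We have $g(s,u)=(s+|g|,ku)$ for an isometry $k$ of $Y$. The union of the axes of $g$ is $\Min(g)=\R\times Y_0$, where $Y_0$ is the fixed set of $k$. The group $C(g)$ preserves $P$ and its splitting, and acts on $\R$ by translations.

For $y\in\p_\infty Y$ and $t\in[0,\pi]$, let $\sigma_y(t)$ be the endpoint of the rays
\begin{equation}\label{ray}
s\mapsto\bigl(s_0+s\cos t,\;c_{uy}(s\sin t)\bigr),\qquad (s_0,u)\in P.
\end{equation}
Then $\sigma_y$ is a semicircle from $g^+$ to $g^-$, and $g\sigma_y=\sigma_{ky}$. Every semicircle from $g^+$ to $g^-$ has this form. Indeed, the rays from the points of an axis to the midpoint of the semicircle make right angles with the axis, so they fill a flat half-plane.

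\begin{Le}\label{hyperbolic}
If $X$ has no 3-flats, then $Y$ is Gromov hyperbolic.
\end{Le}

\begin{proof}
Otherwise some asymptotic cone $Y'$ of $Y$ is not an $\R$-tree, and so has geometric dimension at least 2. Then $\R\times Y'$ has geometric dimension at least 3 and embeds isometrically in an asymptotic cone of $X$. This contradicts Theorem \ref{kleiner}.
\end{proof}

\subsection{Random Walks}\label{walks}

Let a group $G$ act isometrically on $X$, and let $\mu$ be an admissible measure on $G$. Give $G^\Z$ the product measure $\mu^\Z$. For $\omega\in G^\Z$ and $n\ge1$ set
$$Z_n=\omega_1\omega_2\cdots\omega_n,\qquad Z_{-n}=\omega_0^{-1}\omega_{-1}^{-1}\cdots\omega_{-n+1}^{-1}.$$
These are two independent random walks with step distribution $\mu$. By the subadditive ergodic theorem, $d(x_0,Z_nx_0)/n$ converges almost surely to a constant $\ell$, the \emph{drift}.

\begin{Th}\emph{(A. Karlsson, G. Margulis \cite{KM})}\label{km}
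If $\ell>0$, then almost surely there are points $\eta^\pm=\eta^\pm(\omega)\in\p_\infty X$ with $d(Z_{\pm n}x_0,c_{x_0\eta^\pm}(\ell n))=o(n)$.
\end{Th}

The points $\eta^+$ and $\eta^-$ are independent and have the same law $\nu$, called the \emph{hitting measure}. If $T$ is the shift, $(T\omega)_i=\omega_{i+1}$, then $\eta^\pm(T\omega)=\omega_1^{-1}\eta^\pm(\omega)$. It follows that $\nu=\sum_g\mu(g)g_*\nu$. Hence the support of $\nu$, which we always denote by $M$, is a nonempty closed $G$-invariant set.

Two points $p,q\in\p_\infty X$ are \emph{dual} if there are $g_n\in G$ with $g_nx_0\ra p$ and $g_n^{-1}x_0\ra q$. This does not depend on $x_0$.

\begin{Le}\label{hitting}
Suppose $\ell>0$. Then:\newline
\emph{(i)} $\angle_T(p,q)=\pi$ for $\nu\times\nu$-almost every $(p,q)$;\newline
\emph{(ii)} every nonempty $G$-invariant open subset of $M\times M$ has full measure;\newline
\emph{(iii)} there are random elements $W_n$ with law $\mu^{*n}$ such that $(W_nx_0,W_n^{-1}x_0)$ converges to $(\eta^+,\eta^-)$ in probability;\newline
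\emph{(iv)} any two points of $M$ are dual.
\end{Le}

\begin{proof}
(i) The element $Z_{-n}^{-1}Z_n$ has law $\mu^{*2n}$, so $d(Z_{-n}x_0,Z_nx_0)/n\ra2\ell$ in probability. Now apply Theorem \ref{km} and Proposition \ref{basic}(iii).

(ii) For such a set $U$, the event $(\eta^+,\eta^-)\in U$ is $T$-invariant and has positive probability. Since $T$ is ergodic, it has probability 1.

(iii) Let $a=\lceil n/2\rceil$, $b=\lfloor n/2\rfloor$ and $W_n=Z_aZ_{-b}^{-1}$, which has law $\mu^{*n}$. After division by $n$, the distances $d(x_0,Z_ax_0)$, $d(Z_ax_0,W_nx_0)$ and $d(x_0,W_nx_0)$ converge in probability to $\ell/2$, $\ell/2$ and $\ell$. So the comparison angle at $x_0$ between $Z_ax_0$ and $W_nx_0$ tends to 0, and $W_nx_0\ra\eta^+$ in probability. The same argument applies to $W_n^{-1}=Z_{-b}Z_a^{-1}$.

(iv) Along a subsequence the convergence in (iii) is almost sure, so almost every pair is dual. The set of dual pairs is closed, and therefore contains $M\times M$.
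\end{proof}

\section{Branch Points Near an Axis}

In this section we prove the following theorem. The two semicircles in the statement may coincide.

\begin{Th}\label{branch}
Let $\Gamma$ act geometrically on a $CAT(0)$ space $X$ without 3-flats, and let $g\in\Gamma$ be hyperbolic. There are $t_0,\epsilon\in(0,1)$ with the following property. Let $\sigma$, $\sigma'$ be semicircles from $g^+$ to $g^-$, let $0<t\le t_0$, and let $\zeta\in\p_TX$ satisfy $0<d_T(\zeta,\sigma(t))\le\epsilon t$. If the segment from $\sigma(t)$ to $\zeta$ meets $\sigma$ only at $\sigma(t)$, then $d_T(\zeta,g^j\sigma'(\pi-t))>\pi$ for some $j\in\{-1,0,1\}$.
\end{Th}

We use the notation $P=\R\times Y$, $k$, $Y_0$ of Section \ref{parallel}. By Lemma \ref{hyperbolic}, any two distinct points of $\p_\infty Y$ are joined by a line, and there is $\delta>0$ such that every geodesic triangle in $Y$, possibly with ideal vertices, is $\delta$-slim: each side lies in the $\delta$-neighborhood of the union of the other two.

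\subsection{Lines in the Cross Section}

\begin{Le}\label{line}
There is $D>0$ with the following property. If $y,y'\in\p_\infty Y$ and $ky\ne y$, then for some $j\in\{-1,0,1\}$ there is a line from $y$ to $k^jy'$ that meets $N_D(Y_0)$.
\end{Le}

\begin{proof}
The distance to $\Min(g)$ is a $C(g)$-invariant function. By Lemma \ref{centralizer} it is bounded on $X(\{g\},|g|+3\delta)$, say by $D_1$. Hence every $u\in Y$ with $d(u,ku)\le3\delta$ lies in $N_{D_1}(Y_0)$. Set $D=D_1+2\delta$.

Let $\gamma$ be a line from $y$ to $ky$, and $\rho$ a ray from a point of $Y_0$ to $y$. Then $\rho$, $k\rho$ and $\gamma$ form a triangle. The function $d(\rho(s),k\rho(s))$ vanishes at 0 and is unbounded, so it equals $3\delta$ for some $s$. If $d(\rho(s),k\rho(s'))\le\delta$ for some $s'$, then $|s-s'|\le\delta$ and $d(\rho(s),k\rho(s))\le2\delta$, which is false. So $\rho(s)$ is within $\delta$ of $\gamma$, and $\gamma$ contains a point $o\in N_{D_1+\delta}(Y_0)$.

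If $y'=y$ or $y'=ky$, then $\gamma$ is the required line. Otherwise $o$ is within $\delta$ of a line from $y$ to $y'$ or of a line from $ky$ to $y'$. In the first case take $j=0$. In the second case apply $k^{-1}$, which preserves $Y_0$, and take $j=-1$.
\end{proof}

Set $K=D+2\delta+5$ and $\epsilon=1/(4K)$.

\subsection{Rays Almost Parallel to the Axis}

A ray that starts near $\Min(g)$ and is almost parallel to the axis comes close to $P$ before it has moved far in the $Y$ direction. The next two lemmas make this precise.

\begin{Le}\label{attract}
There is $\tau\ge1$ such that $d(c_{zg^\pm}(\tau),P)\le1/4$ for all $z\in N_{K+2}(\Min(g))$.
\end{Le}

\begin{proof}
We treat $g^+$; the argument for $g^-$ is the same. Let $F_s(z)=d(c_{zg^+}(s),P)$. As a function of $s$ this is convex and bounded, hence nonincreasing. Let $c$ be an axis of $g$. The rays $s\mapsto g^{-n}c_{zg^+}(s+n|g|)$, defined for $s\ge-n|g|$, stay within $d(z,c(0))$ of $c(s)$. A subsequence therefore converges to a line parallel to $c$, and this line lies in $P$. Since $P$ is $g$-invariant, $F_s(z)\ra0$ as $s\ra\infty$.

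Each $F_s$ is continuous and $C(g)$-invariant, and $C(g)$ acts cocompactly on $N_{K+2}(\Min(g))$ by Lemma \ref{centralizer}. By Dini's theorem the convergence is uniform on this set.
\end{proof}

Set $t_0=1/(4\tau)$.

\begin{Le}\label{shadow}
Let $0<t\le t_0$ and $y\in\p_\infty Y$, and let $\xi\in\p_TX$ be within $\epsilon t$ of $\sigma_y(t)$ or of $\sigma_y(\pi-t)$. Let $u\in Y$ with $d(u,Y_0)\le K$, let $v\in uy$ with $1\le d(u,v)\le K$, and let $z\in N_2(\R\times\{u\})$. Then there are $z'\in z\xi$ and $u'\in Y$ with
$$d(z,z')\ge1,\qquad z'\in N_1(\R\times\{u'\}),\qquad d(u',v)\le3.$$
\end{Le}

\begin{proof}
Choose $\xi_0\in\{\sigma_y(t),\sigma_y(\pi-t)\}$ with $d_T(\xi,\xi_0)\le\epsilon t$, and let $s=d(u,v)/\sin t$. Since $t/2\le\sin t\le t$, we have $\tau\le1/t\le s\le2K/t$. Put $w=c_{z\xi_0}(s)$ and $z'=c_{z\xi}(s)$.

The point $\xi_0$ is at distance $t$ from $g^+$ or from $g^-$. By Lemma \ref{attract} and Proposition \ref{basic}(iii),
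$$d(c_{z\xi_0}(\tau),P)\le1/4+t\tau\le1/2.$$
The distance to $P$ is nonincreasing along $z\xi_0$, because $\xi_0\in\p_\infty P$. So $w$ is within $1/2$ of $\R\times\{u'\}$ for some $u'\in Y$.

Choose $\tilde z\in\R\times\{u\}$ with $d(z,\tilde z)\le2$. By (\ref{ray}) the point $c_{\tilde z\xi_0}(s)$ lies on $\R\times\{v\}$, and it is within 2 of $w$ since the two rays are asymptotic. Hence $d(u',v)\le3$. Finally $d(z',w)\le\epsilon ts\le1/2$, again by Proposition \ref{basic}(iii).
\end{proof}

\subsection{The Distance Estimate}

Let $\sigma=\sigma_y$, $\sigma'=\sigma_{y'}$, $t$ and $\zeta$ be as in Theorem \ref{branch}, and put $r=d_T(\zeta,\sigma(t))$. Since $0<r<t<1$, Corollary \ref{tree}(i) gives
\begin{equation}\label{tooth}
d_T(\zeta,g^+)=t+r,\qquad d_T(\zeta,g^-)=\pi-t+r.
\end{equation}

\begin{Le}\label{moved}
$ky\ne y$.
\end{Le}

\begin{proof}
Suppose $ky=y$. Let $u_0\in Y_0$ and $\rho=u_0y$, so that $\rho\subset Y_0$. Put $z_0=(0,u_0)$. We construct points $z_n\in z_0\zeta$ and $u_n\in Y$ with
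$$d(z_0,z_n)\ge n,\qquad z_n\in N_1(\R\times\{u_n\}),\qquad d(u_n,\rho)\le\delta+3.$$
Given $z_n$ and $u_n$, let $\bar u$ be the point of $\rho$ nearest to $u_n$, and $v$ the point of $u_ny$ at distance $2\delta+4$ from $u_n$. Then $v$ is not within $\delta$ of the segment $u_n\bar u$, so it is within $\delta$ of $\bar uy\subset\rho$. Lemma \ref{shadow}, applied with $\xi=\zeta$, provides $z_{n+1}$ and $u_{n+1}$.

The points $z_n$ converge to $\zeta$ and stay at bounded distance from the half-plane $\R\times\rho$. Hence $\zeta$ lies on $\sigma$, contrary to the hypothesis.
\end{proof}

By Lemmas \ref{line} and \ref{moved} there are $j\in\{-1,0,1\}$ and a point $o\in N_D(Y_0)$ on a line from $y$ to $k^jy'$. Put
$$\xi=g^j\sigma'(\pi-t)=\sigma_{k^jy'}(\pi-t).$$

\begin{Le}\label{far}
$d_T(\zeta,\xi)>\pi$.
\end{Le}

\begin{proof}
Let $\phi=b_\xi+b_\zeta$ and $c(s)=(s,o)$. By Proposition \ref{basic}(iv) and (\ref{tooth}),
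\begin{align*}
\lim_{s\ra\infty}\phi(c(s))/s&=\cos t-\cos(t+r)>0,\\
\lim_{s\ra\infty}\phi(c(-s))/s&=\cos(t-r)-\cos t>0.
\end{align*}
Since $\phi$ is Lipschitz, each sublevel set of $\phi$ meets the tube $N_{\delta+5}(\R\times\{o\})$ in a bounded set.

Suppose $d_T(\zeta,\xi)\le\pi$, and let $p$ be the midpoint of a minimal geodesic from $\zeta$ to $\xi$. By Corollary \ref{monotone}, $\phi$ is nonincreasing along rays to $p$, and $b_p$ is nonincreasing along rays to $\xi$ or $\zeta$. The function $\phi$ is also nonincreasing along rays to $\xi$ or $\zeta$, because one summand decreases at unit speed and the other is 1-Lipschitz.

We now move alternately towards $p$ and back into the tube. Starting from $z_0=(0,o)$ and $u_0=o$, we construct $z_n\in X$ and $u_n\in Y$ with
\begin{gather*}
z_n\in N_1(\R\times\{u_n\}),\qquad d(u_n,o)\le\delta+4,\\
\phi(z_n)\le\phi(z_0),\qquad b_p(z_n)\le b_p(z_0)-n.
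\end{gather*}
Given $z_n$ and $u_n$, let $z=c_{z_np}(1)$. Then $z\in N_2(\R\times\{u_n\})$, $\phi(z)\le\phi(z_n)$ and $b_p(z)=b_p(z_n)-1$. By slimness, one of the rays from $u_n$ to $y$ and to $k^jy'$ has a point within $\delta$ of $o$. Let $v$ be the point one unit further along this ray. Then
$$d(v,o)\le\delta+1,\qquad 1\le d(u_n,v)\le2\delta+5\le K,\qquad d(u_n,Y_0)\le K.$$
Apply Lemma \ref{shadow} to the ray $z\zeta$ in the first case, and to the ray $z\xi$ in the second. It provides $z_{n+1}$ on that ray and $u_{n+1}$ with $z_{n+1}\in N_1(\R\times\{u_{n+1}\})$ and $d(u_{n+1},o)\le\delta+4$. Neither $\phi$ nor $b_p$ increases from $z$ to $z_{n+1}$, so the induction continues.

The points $z_n$ lie in the tube and in a sublevel set of $\phi$, so they form a bounded set. But $b_p(z_n)\ra-\infty$, a contradiction.
\end{proof}

With Lemma \ref{far}, Theorem \ref{branch} is proved.

\section{Free Subgroups}

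In this section $X$ is an arbitrary proper $CAT(0)$ space, $G$ is a group acting isometrically on $X$, and $\mu$ is an admissible measure on $G$ with positive drift. We keep the notation $\nu$, $M$ of Section \ref{walks}.

\begin{Def}\label{defgap}
A \emph{gap} is a pair $(A,r)$, where $A\subset\p_\infty X$ is closed and $G$-invariant and $0<r<\pi/2$, such that:\newline
(a) for every $p\in M$ there is $a\in A$ with $\angle_T(a,p)\le r$;\newline
(b) for some $p,q\in M$ there is no $a\in A$ with $\angle_T(a,p)\le r$ and $\angle_T(a,q)\le\pi-r$.
\end{Def}

Call $(g_1,g_2)\in G\times G$ a \emph{free pair} if $d(x_0,wx_0)\ge m$ for every reduced word $w$ of length $m$ in $g_1^{\pm1}$, $g_2^{\pm1}$. A free pair freely generates a free group whose orbit maps are quasi-isometric embeddings.

\begin{Th}\label{criterion}
If there is a gap, then the probability that two independent elements with law $\mu^{*n}$ form a free pair tends to $1$ as $n\ra\infty$.
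\end{Th}

\subsection{$\pi$-Convergence}

The last assertion of the next lemma is the $\pi$-convergence property of \cite{PS}. We include a proof because we also need the estimate on Busemann functions.

\begin{Le}\label{piconv}
Let $g_n$ be isometries of $X$ with $g_nx_0\ra p\in\p_\infty X$ and $g_n^{-1}x_0\ra q\in\p_\infty X$, and let $L_n=d(x_0,g_nx_0)$. Suppose $a_n\ra a$ and $g_na_n\ra a'$ in $\p_\infty X$. Then
$$-\cos\angle_T(a',p)\le\limsup_{n\ra\infty}\frac{b_{g_na_n}(g_nx_0)}{L_n}\le\cos\angle_T(a,q).$$
In particular $\angle_T(a',p)\le\pi-\angle_T(a,q)$.
\end{Le}

\begin{proof}
Let $c_n:[0,L_n]\ra X$ be the geodesic from $x_0$ to $g_nx_0$. The function $\beta_n=b_{g_na_n}\circ c_n$ is convex and $\beta_n(0)=0$. So for fixed $s>0$ and large $n$,
$$\frac{\beta_n(s)}{s}\le\frac{\beta_n(L_n)}{L_n}\le\frac{\beta_n(L_n)-\beta_n(L_n-s)}{s}=-\frac{b_{a_n}(g_n^{-1}c_n(L_n-s))}{s}.$$
As $n\ra\infty$ we have $c_n(s)\ra c_{x_0p}(s)$ and $g_n^{-1}c_n(L_n-s)\ra c_{x_0q}(s)$. Hence the outer terms converge to $b_{a'}(c_{x_0p}(s))/s$ and $-b_a(c_{x_0q}(s))/s$. Now let $s\ra\infty$ and use Proposition \ref{basic}(iv).
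\end{proof}

For $a\in\p_\infty X$ define $\rad(a)=\sup_{q\in M}\angle_T(a,q)$.

\begin{Cor}\label{near}
Let $A\subset\p_\infty X$ be closed and $G$-invariant, $a\in A$ and $p\in M$. Then there is $a'\in A$ with $\angle_T(a',p)\le\pi-\rad(a)$.
\end{Cor}

\begin{proof}
Every $q\in M$ is dual to $p$ by Lemma \ref{hitting}(iv). So Lemma \ref{piconv}, with $a_n=a$, gives a point of $A$ at angle at most $\pi-\angle_T(a,q)$ from $p$. Take for $a'$ a point where the lower semicontinuous function $\angle_T(\cdot,p)$ attains its minimum on the compact set $A$.
\end{proof}

\subsection{Ping-Pong Across a Gap}

Let $(A,r)$ be a gap, and let $U$ be the set of all pairs $(p,q)\in M\times M$ with the property in Definition \ref{defgap}(b). Set $I=\{\pm1,\pm2\}$.

\begin{Le}\label{pingpong}
Let $p_i\in M$ $(i\in I)$ satisfy $(p_i,p_j)\in U$ whenever $i\ne j$. Let $g_{i,n}\in G$ satisfy $g_{-i,n}=g_{i,n}^{-1}$ and $g_{i,n}x_0\ra p_i$ as $n\ra\infty$. Then $(g_{1,n},g_{2,n})$ is a free pair for all large $n$.
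\end{Le}

\begin{proof}
Set
\begin{align*}
K_i&=\{a\in A:\angle_T(a,p_i)\le r\},\\
O_i&=\{a\in A:\angle_T(a,p_j)>\pi-r\text{ for all }j\ne i\}.
\end{align*}
By lower semicontinuity $K_i$ is compact and $O_i$ is open in $A$. The set $K_i$ is nonempty by Definition \ref{defgap}(a), and $K_i\subset O_i$ by the definition of $U$. Choose a compact neighborhood $V_i$ of $K_i$ in $A$ with $V_i\subset O_i$.

We claim that for all large $n$,
\begin{equation}\label{step}
g_{i,n}a\in V_i\quad\text{and}\quad b_{g_{i,n}a}(g_{i,n}x_0)\le-1\qquad\text{whenever }a\in V_j,\ j\ne-i.
\end{equation}
If not, then along a subsequence (\ref{step}) fails for fixed $i$, $j$ and points $a_n\in V_j$ with $a_n\ra a\in V_j$ and $g_{i,n}a_n\ra a'\in A$. Since $j\ne-i$, we have $\angle_T(a,p_{-i})>\pi-r>\pi/2$. By Lemma \ref{piconv}, $a'\in K_i$ and $b_{g_{i,n}a_n}(g_{i,n}x_0)\ra-\infty$. So (\ref{step}) does hold for $a_n$ when $n$ is large. This proves the claim.

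Fix $n$ satisfying (\ref{step}) and write $g_i=g_{i,n}$. Let $w=g_{i_1}\cdots g_{i_m}$ be a reduced word, and put $w_l=g_{i_1}\cdots g_{i_l}$, $w_0=1$. Pick $a_{m+1}\in V_{i_m}$ and define $a_l=g_{i_l}a_{l+1}$ for $l=m,\dots,1$. By (\ref{step}) and downward induction, $a_l\in V_{i_l}$ and $b_{a_l}(g_{i_l}x_0)\le-1$. Since $a_1=w_{l-1}a_l$,
$$b_{a_1}(w_lx_0)-b_{a_1}(w_{l-1}x_0)=b_{a_l}(g_{i_l}x_0)\le-1.$$
Summing over $l$ gives $b_{a_1}(wx_0)\le-m$, and so $d(x_0,wx_0)\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By lower semicontinuity, the complement of $U$ is the projection of a closed subset of $A\times M\times M$. So $U$ is open. It is also nonempty and $G$-invariant, and hence has full measure by Lemma \ref{hitting}(ii).

Let $\omega,\omega'\in G^\Z$ be independent. Put $p_{\pm1}=\eta^\pm(\omega)$, $p_{\pm2}=\eta^\pm(\omega')$, $g_{1,n}=W_n(\omega)$ and $g_{2,n}=W_n(\omega')$, with $W_n$ as in Lemma \ref{hitting}(iii). The four points $p_i$ are independent with law $\nu$, so almost surely $(p_i,p_j)\in U$ for all $i\ne j$. Every subsequence of the integers has a further subsequence along which $g_{i,n}x_0\ra p_i$ almost surely for all $i\in I$. By Lemma \ref{pingpong}, the probability that $(g_{1,n},g_{2,n})$ is a free pair tends to 1 along this further subsequence. Hence it tends to 1.
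\end{proof}

\section{Existence of Gaps}

The purpose of this section is to prove:

\begin{Th}\label{gap}
Let $\Gamma$ act geometrically on a $CAT(0)$ space $X$ without 3-flats, let $G\le\Gamma$, and let $\mu$ be an admissible measure on $G$ with positive drift. Then either $G$ fixes a point of $\p_\infty X$ or there is a gap.
\end{Th}

For the whole section we assume that there is no gap. We use this assumption in the following form.

\begin{Le}\label{levels}
\emph{(i)} $d_T(p,q)\le\pi$ for all $p,q\in M$.\newline
\emph{(ii)} Let $p,q\in M$ with $\angle_T(p,q)=\pi$, and let $0<r<\pi/2$. Let $A$ be a closed $G$-invariant set satisfying Definition \ref{defgap}\emph{(a)}, for instance $A=M$. Then there is a semicircle $\sigma$ from $p$ to $q$ with $\sigma(r)\in A$.
\end{Le}

\begin{proof}
Since $(A,r)$ is not a gap, for any $p,q\in M$ there is $a\in A$ with $d_T(a,p)\le r$ and $d_T(a,q)\le\pi-r$. Taking $A=M$ gives (i). If $\angle_T(p,q)=\pi$, then both inequalities are equalities, and the segments $pa$ and $aq$ form a semicircle.
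\end{proof}

The function $\rad$ is $G$-invariant and lower semicontinuous. Let $R$ be its minimum on $\p_\infty X$, and let
$$A_0=\{a\in\p_\infty X:\rad(a)=R\}$$
be the set of circumcenters of $M$. It is nonempty, closed and $G$-invariant. By Lemma \ref{hitting}(i) we may fix $p,q\in M$ with $\angle_T(p,q)=\pi$. In particular $\pi/2\le R\le\pi$.

\subsection{Circumradius Less Than $\pi$}

\begin{Le}\label{separated}
If $R<\pi$, then distinct points of $A_0$ are at Tits distance at least $2(\pi-R)$.
\end{Le}

\begin{proof}
Suppose $a,a'\in A_0$ and $0<d_T(a,a')<2(\pi-R)$. Let $m$ be the midpoint of $aa'$. For any $\xi\in M$ the triangle with vertices $a$, $a'$, $\xi$ has perimeter less than $2\pi$. By Corollary \ref{tree}(ii), $m$ lies on $\xi a$ or on $\xi a'$, so $d_T(m,\xi)\le R-d_T(a,a')/2$. Thus $\rad(m)<R$, which is impossible.
\end{proof}

\begin{Le}\label{small}
If $R<\pi$, then $G$ fixes a point of $\p_\infty X$.
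\end{Le}

\begin{proof}
Suppose first that $R=\pi/2$ and that $A_0$ contains two points $a\ne a'$. By Lemma \ref{separated}, every point of $M$ is the midpoint of a semicircle from $a$ to $a'$. By Corollary \ref{tree}(iii), distinct points of $M$ are then at distance $\pi$. But Lemma \ref{levels}(ii) gives a point of $M$ at distance $\pi/4$ from $p$. So if $R=\pi/2$, then $A_0$ is a single point, which is fixed by $G$.

It remains to exclude $\pi/2<R<\pi$. Put $\theta=\pi-R$, and choose $r_1,r_2$ with
$$\theta<r_1<r_2<\pi/2,\qquad r_2-r_1<\theta.$$
By Corollary \ref{near}, every point of $M$ is within $\theta$ of a point of $A_0$. Lemma \ref{levels}(ii) therefore gives semicircles $\sigma_1$, $\sigma_2$ from $p$ to $q$ with $\sigma_i(r_i)\in A_0$. Applied to the set $M$ and the pair $(q,p)$, it also gives a semicircle $\sigma$ from $p$ to $q$ with $\sigma(\pi-r_1)\in M$. If $\sigma_i\ne\sigma$, then by Corollary \ref{tree}(iii)
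$$d_T(\sigma_i(r_i),\sigma(\pi-r_1))=\pi-(r_i-r_1)>R,$$
contradicting $\rad(\sigma_i(r_i))=R$. Hence $\sigma_1=\sigma_2=\sigma$. Now $\sigma(r_1)$ and $\sigma(r_2)$ are distinct points of $A_0$ at distance less than $\theta$, contradicting Lemma \ref{separated}.
\end{proof}

\subsection{Circumradius Equal to $\pi$}

\begin{Le}\label{opposite}
Suppose $R=\pi$. Then for every $\xi\in\p_\infty X$ we have $\angle_T(\xi,\eta)=\pi$ for $\nu$-almost every $\eta$.
\end{Le}

\begin{proof}
Let $f(\xi)=\int\angle_T(\xi,\eta)\,d\nu(\eta)$. By Fatou's lemma $f$ is lower semicontinuous, so the set $A$ where $f$ is minimal is nonempty and closed. From $\nu=\sum_g\mu(g)g_*\nu$ we get $f(\xi)=\sum_g\mu(g)f(g^{-1}\xi)$. Hence $A$ is invariant under the support of $\mu$, and so under $G$. Since $\rad$ is identically $\pi$, Corollary \ref{near} shows that $M\subset A$. By Lemma \ref{hitting}(i), $f=\pi$ at some point of $M$. So the minimum of $f$ is $\pi$.
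\end{proof}

The existence of a hyperbolic element in the next lemma is a special case of the theorem of \cite{HIJKW} on torsion subgroups. We give the short argument.

\begin{Le}\label{axis}
The group $G$ contains a hyperbolic isometry $g$. If $R=\pi$, then $g^+,g^-\in M$.
\end{Le}

\begin{proof}
Let $N\ge2$ bound the orders of the finite subgroups of $\Gamma$, and choose $x\in X$ with $\angle_x(p,q)>\pi-2\pi/N$. Since $p$ and $q$ are dual, Proposition \ref{basic}(ii) gives $g\in G$ with $gx\ne x$ and $\angle_x(gx,g^{-1}x)>\pi-2\pi/N$. If $g$ had finite order, then $x,gx,g^2x,\dots$ would be the vertices of a closed polygon with $m\le N$ sides and equal angles. The angle sum of such a polygon in a $CAT(0)$ space is at most $(m-2)\pi$, so each angle would be at most $\pi-2\pi/N$. Hence $g$ has infinite order and is hyperbolic.

If $R=\pi$, then by Lemma \ref{opposite} there is $\eta\in M$ with $\angle_T(\eta,g^-)=\pi$. By Lemma \ref{piconv}, $g^n\eta\ra g^+$, so $g^+\in M$. In the same way $g^-\in M$.
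\end{proof}

\begin{Le}\label{large}
$R\ne\pi$.
\end{Le}

\begin{proof}
Suppose $R=\pi$. Let $g$ be as in Lemma \ref{axis}, and let $t=t_0$ and $\epsilon$ be given by Theorem \ref{branch}. Applying Lemma \ref{levels}(ii) to the pairs $(g^+,g^-)$ and $(g^-,g^+)$, we find semicircles $\sigma$, $\sigma'$ from $g^+$ to $g^-$ with
$$\sigma(t)\in M,\qquad\sigma'(\pi-t)\in M.$$
By Lemma \ref{opposite} there is $\eta\in M$ with $\angle_T(\sigma(s),\eta)=\pi$ for all rational $s\in[0,\pi]$, and hence, by the triangle inequality, for all $s\in[0,\pi]$.

Now apply Lemma \ref{levels}(ii) to the pair $(\sigma(t),\eta)$. It gives a semicircle $\alpha$ from $\sigma(t)$ to $\eta$ with $\zeta=\alpha(\epsilon t)\in M$. Every point of $\alpha$ other than $\sigma(t)$ is at distance less than $\pi$ from $\eta$, and so does not lie on $\sigma$. By Theorem \ref{branch}, $d_T(\zeta,g^j\sigma'(\pi-t))>\pi$ for some $j$. Both points lie in $M$, which contradicts Lemma \ref{levels}(i).
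\end{proof}

Lemmas \ref{small} and \ref{large} together prove Theorem \ref{gap}.

\section{The Tits Alternative}

In this section $\Gamma$ acts geometrically on a $CAT(0)$ space $X$ without 3-flats.

\subsection{Subgroups of $\Gamma$}

\begin{Th}\label{random}
Let $G\le\Gamma$ be finitely generated and not virtually abelian, and let $\mu$ be an admissible measure on $G$. Then, with probability tending to $1$ as $n\ra\infty$, two independent elements with law $\mu^{*n}$ freely generate a free group that is undistorted in $\Gamma$.
\end{Th}

\begin{proof}
Orbit maps $\Gamma\ra X$ are quasi-isometries. So it suffices to show that the two elements form a free pair, for some fixed base point, with probability tending to 1.

The group $G$ is not amenable (\cite{AB}). By Kesten's theorem (\cite{Ke}) there is $\lambda<1$ with $\mu^{*n}(g)\le\lambda^n$ for all $g$ and $n$. The number of $\gamma\in\Gamma$ with $d(x_0,\gamma x_0)\le s$ grows at most exponentially in $s$. Hence, for small $c>0$, the probability that $d(x_0,Z_nx_0)\le cn$ tends to 0. So $\mu$ has positive drift. If $G$ fixes no point of $\p_\infty X$, then Theorems \ref{gap} and \ref{criterion} finish the proof.

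Suppose $G$ fixes $\xi\in\p_\infty X$, and let $S$ be the support of $\mu$. For large $a$ the set $X(S,a)$ contains the ray $x_0\xi$. By Lemma \ref{centralizer}, $C(S)$ acts geometrically on this unbounded $CAT(0)$ space. So it contains an element $h$ of infinite order (\cite{Sw}). Then $G\le C(h)$ acts on the parallel set $\R\times Y$ of $h$, by translations on the first factor. Since $\mu$ is symmetric, the drift in $\R$ is zero. Hence $\mu$ has positive drift for the action of $G$ on $Y$.

Let $M_Y\subset\p_\infty Y$ be the support of the hitting measure for this action. It has at least two points by Lemma \ref{hitting}(i). By Lemma \ref{hyperbolic}, distinct points of $\p_\infty Y$ are at Tits angle $\pi$, so $(M_Y,\pi/4)$ is a gap. By Theorem \ref{criterion}, the two elements form a free pair for the action on $Y$ with probability tending to 1. Since the projection $\R\times Y\ra Y$ is 1-Lipschitz and equivariant, they then form a free pair for the action on $X$.
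\end{proof}

\begin{Th}\label{main}
Every subgroup of $\Gamma$ either is virtually $\Z^k$ with $k\le2$, or contains a free group of rank two that is undistorted in $\Gamma$.
\end{Th}

\begin{proof}
An amenable subgroup is virtually $\Z^k$ (\cite{AB}), and $k\le2$ by the flat torus theorem. A nonamenable subgroup contains a finitely generated nonamenable subgroup, to which Theorem \ref{random} applies.
\end{proof}

\subsection{Applications}

\begin{Cor}\label{two}
Let $g_1,g_2\in\Gamma$ be hyperbolic. Then either some nontrivial powers of $g_1$ and $g_2$ commute, or $\langle g_1,g_2\rangle$ contains a free group of rank two. The second case occurs whenever $d_T(g_1^+,g_2^+)$ and $d_T(g_1^+,g_2^-)$ both exceed $\pi/2$.
\end{Cor}

\begin{proof}
The first assertion follows from Theorem \ref{main}. Commuting powers act by translations on a common flat, so in that case $g_1^+$ is within $\pi/2$ of $g_2^+$ or of $g_2^-$.
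\end{proof}

The standard action of $\Z^2$ on $\R^2$ shows that the strict inequalities are needed.

\begin{Cor}\label{classes}
In each of the following groups, every subgroup is virtually abelian or contains a free group of rank two:\newline
\emph{(i)} a group acting geometrically on a $CAT(0)$ space of topological dimension at most $2$, or on one whose ideal boundary has topological dimension at most $1$;\newline
\emph{(ii)} the fundamental group of a closed nonpositively curved Riemannian manifold whose universal cover has no 3-flats;\newline
\emph{(iii)} the fundamental group of a closed nonpositively curved real analytic Riemannian manifold, provided this group does not contain $\Z^3$.
\end{Cor}

\begin{proof}
In (i) there are no 3-flats, since a 3-flat has dimension 3 and its ideal boundary is a 2-sphere. In (iii), a 3-flat in the universal cover would yield an immersed flat 3-torus, and so a subgroup $\Z^3$, by a theorem of V. Bangert and V. Schroeder (\cite{BS}). Thus Theorem \ref{main} applies in all three cases.
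\end{proof}

\end{document}
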